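\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Unknottedness of symplectic quadrics}
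\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every symplectic hypersurface of degree two in $\CP^n$, $n\ge 4$, is smoothly isotopic to the complex quadric. We also show that the degree is optimal: for all $d\ge 3$ and $n\ge 8$ there is a symplectic hypersurface of degree $d$ in $\CP^n$ whose complement does not have the homotopy type of an $n$-dimensional complex.
\end{abstract}

\maketitle

\section{Introduction}

The border between rigidity and flexibility for symplectic submanifolds runs through codimension two. In codimension at least four they obey an $h$-principle \cite{Gro86}. In codimension two they become holomorphic hypersurfaces for a suitable almost complex structure, and positivity of intersections constrains them. The basic test case is a \emph{symplectic hypersurface} in $\CP^n$, that is, a closed submanifold of real codimension two on which the Fubini--Study form is non-degenerate. Gromov \cite{Gro85} proved that symplectic lines and conics in $\CP^2$ are isotopic to complex ones. This started the symplectic isotopy problem, which Sikorav \cite{Sik}, Shevchishin \cite{She} and Siebert--Tian \cite{ST} solved in degrees up to $3$, $6$ and $17$ respectively.

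In higher dimensions, Donaldson's hypersurfaces of large degree satisfy the Lefschetz hyperplane theorem \cite{Don}, are unique up to isotopy \cite{Aur}, and have Weinstein complements \cite{Gir}. These results concern approximately holomorphic hypersurfaces, and do not apply to an arbitrary one. Zhou \cite{Zho25} recently studied a local problem with no such assumption, namely the smooth unknottedness of symplectic fillings of the standard $S^{2n-1}\subset S^{2n+1}$ in the ball. We consider the global problem. Call a symplectic hypersurface in $\CP^n$ \emph{unknotted} if a smooth ambient isotopy takes it to a complex hypersurface.

\begin{question}\label{q}
For which $d$ is every symplectic hypersurface of degree $d$ in $\CP^n$ unknotted?
\end{question}

Our main result extends the smooth form of Gromov's theorem on conics to higher dimensions.

\begin{theorem}\label{thm:main}
For $n\ge 4$, every symplectic hypersurface of degree $2$ in $\CP^n$ is unknotted.
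\end{theorem}

Nothing is assumed about the topology of the hypersurface. The symplectic content of Theorem \ref{thm:main} is the following statement, which also covers $n=3$.

\begin{theorem}\label{thm:homotopy}
Let $X\subset\CP^n$, $n\ge 3$, be a symplectic hypersurface of degree $2$. Then $X$ is simply connected, and $\CP^n\setminus X$ is diffeomorphic to a vector bundle over $\RP^n$. In particular, the pair $(\CP^n,X)$ is $(n-1)$-connected.
\end{theorem}

Rigidity already fails for cubics.

\begin{theorem}\label{thm:knotted}
For all $d\ge 3$ and $n\ge 8$ there is a symplectic hypersurface $X\subset \CP^n$ of degree $d$ such that the $d$-fold cyclic cover $F$ of $\CP^n\setminus X$ has $H_{n+1}(F;\F_p)\ne 0$ for every prime $p$ dividing $d$. Hence $\CP^n\setminus X$ admits no Weinstein structure, and $X$ is knotted.
\end{theorem}

Degree one is the projective counterpart of the problem in \cite{Zho25}. We include its short proof in Proposition \ref{prop:hyperplane}, with no claim of novelty. This answers Question \ref{q} in high dimensions.

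\begin{cor}\label{cor:degree}
Let $n\ge 8$. All symplectic hypersurfaces of degree $d$ in $\CP^n$ are unknotted if and only if $d\le 2$.
\end{cor}

\begin{remark}
The isotopies we produce are smooth, and we do not claim that they can be made symplectic. We also do not settle the isotopy class of a quadric in $\CP^3$, or the case $d\ge 3$, $n\le 7$.
\end{remark}

Our starting point is the idea of \cite{Zho25}, which has its roots in \cite{McD}. One makes the hypersurface holomorphic and sweeps out the ambient space, with degree one, by holomorphic curves whose intersections with the hypersurface are known. Cycles can then be pushed along these curves. For a quadric, this determines the fundamental groups. It does not directly give the homology, because a line meets a quadric twice. The new step is to replace $X=\{f=0\}$ by its Thom--Sebastiani double $\{f(x)=f(y)\}\subset\CP^{2n+1}$. The double is again symplectic, and it contains two disjoint linear subspaces however $X$ is knotted. A line which joins them and meets the double a third time lies inside it. Zhou's argument therefore applies \emph{within} the double, and a K\"unneth formula returns the integral homology of the Milnor fibre of $f$.

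The closest related results concern fillings of the unit cotangent bundle of a sphere \cite{KO}. There the quadric is standard and the ambient space is unknown, while our situation is the opposite one. See also \cite{Zho26} for recent work on the recognition of $\CP^n$ and on rigidity of fillings. Theorem \ref{thm:knotted} builds on Auroux's disconnected symplectic hyperplane sections of the four-torus, recorded in \cite{Gir}. We move them to a K3 surface, which we then realize as a component of the singular locus of a complex hypersurface.

We construct the double in \S\ref{s2} and study holomorphic lines in \S\ref{s3}. Theorem \ref{thm:homotopy} is proved in \S\ref{s4}, Theorem \ref{thm:main} in \S\ref{s5}, and Theorem \ref{thm:knotted} in \S\ref{s6}.

\section{Defining functions and the double}\label{s2}

\subsection{Defining functions}
Throughout, $n\ge 3$ and $h$ is the hyperplane class. Let $X\subset \CP^n$ be a symplectic hypersurface, oriented by the symplectic form and Poincar\'e dual to $dh$. Each component has positive degree and $h^2\ne 0$, so $X$ is connected. We write $M=\CP^n\setminus X$. Then $H_1(M)=\Z/d$, generated by a meridian.

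A \emph{defining function} of $X$ is a smooth section of $\cO(d)$ that cuts out $X$ transversely with the correct coorientation. We view it as a function $f\colon\C^{n+1}\to\C$ with $f(\lambda x)=\lambda^df(x)$ for $\lambda\in\C$. Its \emph{link} is $K=f^{-1}(0)\cap S^{2n+1}$, a circle bundle over $X$. Its \emph{Milnor fibre} is $F=f^{-1}(1)$, the connected $d$-fold cyclic cover of $M$. By homogeneity, $\arg f$ is an open book on $S^{2n+1}$ with binding $K$, page $F$ and monodromy $T=e^{2\pi i/d}$.

Let $P(f)=\{\re f,\im f\}$ be the Poisson bracket, normalized so that $P(z)=1$ on $\C$. It is a positive constant multiple of $|\partial f|^2-|\bar\partial f|^2$. A section of $\cO(d)$ is a defining function of a symplectic hypersurface if and only if $P(f)>0$ on $f^{-1}(0)\setminus\{0\}$.

\begin{proposition}\label{prop:positive}
$X$ has a defining function $f$ with $P(f)>0$ on all of $\C^{n+1}\setminus\{0\}$.
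\end{proposition}

\begin{proof}
Take any defining function $f_1$. Away from its zeros write $f_1=|x|^d\rho\, e^{i\theta}$, so that $\rho$ is a function on $\CP^n$. The Hamiltonian vector field of $\log|x|$ is $|x|^{-2}$ times the generator of the circle action. Therefore $\{d\log|x|,\theta\}=d^2/|x|^2$, and
\[
\{\log\rho,\theta\}=\frac{P(f_1)}{|f_1|^2}-\frac{d^2}{|x|^2}.
\]
This is positive where $0<\rho\le\epsilon$, for some $\epsilon>0$. Choose a non-decreasing smooth function $\chi$ with $\chi(\rho)=\rho$ near $0$ and $\chi$ constant for $\rho\ge\epsilon$. Put $f=|x|^d\chi(\rho)e^{i\theta}$. Then $f=f_1$ near $X$, and away from $X$
\[
\frac{P(f)}{|f|^2}=\frac{d^2}{|x|^2}+\frac{\rho\chi'(\rho)}{\chi(\rho)}\{\log\rho,\theta\}>0.\qedhere
\]
\end{proof}

\subsection{The double of a quadric}
Now let $d=2$, and take $f$ from Proposition \ref{prop:positive}. It is $C^1$ at the origin, with $\rd f(0)=0$. Hence
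\[
f^+(x,y)=f(x)-f(y)
\]
is a $C^1$ section of $\cO(2)$ over $\CP^{2n+1}$, and $P(f^+)=P(f)(x)+P(f)(y)>0$. Since $f$ is even, $f^+$ vanishes on the disjoint linear subspaces
\[
\Lambda_\pm=\{y=\pm x\}\cong\CP^n .
\]
It is smooth near $\Lambda_\pm$. Approximate $f^+$ in $C^1$ by a smooth section, without changing it near $\Lambda_\pm$. The zero set is a smooth symplectic hypersurface $Y\subset\CP^{2n+1}$ of degree $2$ containing $\Lambda_\pm$. We call $Y$ the \emph{double} of $X$. Its link $K_Y$ is homeomorphic to that of $f^+$.

The first step of the next proof is the classical join theorem \cite{SebT,Oka}. We recall the argument because $f$ is not holomorphic.

\begin{proposition}\label{prop:join}
Suppose that, for every prime $p$, the homology $H_*(K_Y;\F_p)$ has total dimension at most $4$ and vanishes outside the degrees $0,2n,2n+1,4n+1$. Then $F$ has the integral homology of $S^n$.
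\end{proposition}

\begin{proof}
Cover $F^+=\{f^+=1\}$ by $U_1=\{\re f(x)<2/3\}$ and $U_2=\{\re f(x)>1/3\}$. On $U_1$ the value $f(y)=f(x)-1$ lies in the left half-plane. Dividing $y$ by a square root of $f(y)$ identifies $U_1$ with $\{x:\re f(x)<2/3\}\times F$, and the first factor is star-shaped. In the same way $U_2\simeq F$ and $U_1\cap U_2\simeq F\times F$, and the two inclusions become the two projections. These identifications commute with the monodromy $-1$. Put $V=\widetilde H_*(F;\F_p)$. The Mayer--Vietoris sequence gives
\[
\widetilde H_{j+1}(F^+;\F_p)\cong (V\otimes V)_j,
\]
with monodromy $T\otimes T$.

The complement of the link of $f^+$ is the mapping torus of the monodromy. By the Wang sequence and Alexander duality, $H_*(K_Y;\F_p)$ has total dimension $2+2\dim (V\otimes V)^{T\otimes T}$. So the invariant subspace has dimension at most one.

If $p$ is odd, this dimension is $v_+^2+v_-^2$, where $v_\pm$ are the dimensions of the eigenspaces of $T$ on $V$. If $p=2$, then $(1-T\otimes T)^2=0$, so $\dim (V\otimes V)\le 2$. In both cases $\dim V\le 1$. Moreover $V\neq0$, because $\chi(F)=2\chi(M)$ is even. Let $a$ be the degree of $V$. The invariant class gives homology of the mapping torus in degrees $2a+1$ and $2a+2$, and hence homology of $K_Y$ in degrees $4n-2a$ and $4n+1-2a$. Thus $a=n$. This holds for all $p$, and $F$ has the homotopy type of a finite complex, so the claim follows.
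\end{proof}

\section{Holomorphic curves}\label{s3}

\subsection{Lines and intersection numbers}
Let $X$ be a symplectic hypersurface of degree $d$ in a projective space, and let $J$ be a tame almost complex structure preserving $TX$. A \emph{line} is a $J$-holomorphic sphere of degree one. We use three standard facts.

\begin{itemize}
\item[(L1)] Lines are simple and cannot bubble. So regular moduli spaces of lines with disjoint incidence conditions are closed oriented manifolds, and their counts do not depend on $J$ \cite{MS}. The count is one for lines through two points. It is also one for lines in $\CP^{2n+1}$ that pass through a point and meet two disjoint linear subspaces of dimension $n$.
\item[(L2)] A line not contained in $X$ meets $X$ in $d$ points, counted with positive multiplicities. A point of tangency has multiplicity at least two \cite[\S7]{CM}.
\item[(L3)] Along a line contained in $X$, the normal part of the linearized operator is a real Cauchy--Riemann operator on a line bundle of degree $d$. It is surjective, its kernel has real dimension $2d+2$, and a non-zero element of the kernel has exactly $d$ zeros, counted with positive multiplicities \cite[Appendix C]{MS}.
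\end{itemize}

By (L3), evaluation at $d+1$ distinct points is an isomorphism on the normal kernel. For $d=2$, so is evaluation at two distinct points together with the derivative at one of them.

We always impose at most two incidence conditions in $X$, and choose $J$ generically among the structures preserving $TX$. This makes the moduli spaces regular. Indeed, perturbing $J|_{TX}$ makes the constrained lines in $X$ regular as curves in $X$, and by (L3) they are then regular in the ambient space. The other lines are made regular by perturbing $J$ away from $X$.

Topological information is extracted by the following lemma. Covering arguments of this kind also appear in \cite{Pie}.

\begin{lemma}\label{lem:degree}
Let $e\colon U\to N$ be a proper map of degree $\pm1$ between oriented manifolds of the same dimension, with $N$ connected. Then $e$ is surjective on homology with any constant coefficients. If $e$ lifts to a connected covering space of $N$, that covering is trivial.
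\end{lemma}

\begin{proof}
Up to sign, the Umkehr map defined by Poincar\'e duality is a right inverse of $e_*$. A lift $\hat e$ is proper, and $\deg e$ is the sum of the local degrees of $\hat e$ over a fibre of the covering. These local degrees are all equal, and only finitely many of them are non-zero. Hence the fibre is a single point.
\end{proof}

\subsection{Lines that detect the fundamental groups}
In this subsection $X\subset\CP^n$ has degree two.

\begin{proposition}\label{prop:pi1M}
$\pi_1(M)=\Z/2$.
\end{proposition}

\begin{proof}
Fix $x\in X$ and a small ball $B$ around $x$ with $\pi_1(B\setminus X)=\Z$. Let $\widehat M\to M$ be the covering that corresponds to the image of this group, and fix a lift of $B\setminus X$ to $\widehat M$. Let $\cU$ be the universal curve over the space of lines with a marked point mapped to $x$. By (L1), the evaluation map $\ev^{-1}(M)\to M$ is proper of degree one.

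Let $u$ be such a line, not contained in $X$. By (L2), $u^{-1}(M)$ is the complement of the marked point and of at most one other point. So its fundamental group is generated by a small loop around the marked point. Hence $u|_{u^{-1}(M)}$ has a unique lift to $\widehat M$ that agrees with the chosen lift near the marked point.

These lifts are continuous in $u$. To see this, take a closed disc $D$ around the marked point with $u(D)\subset B$. For every nearby line $u'$, the set $D\setminus u'^{-1}(X)$ is connected and is mapped into $B$. So on this whole set the lift of $u'$ is given by the chosen lift of $B\setminus X$.

By Lemma \ref{lem:degree}, $\widehat M=M$. Thus $\pi_1(M)$ is cyclic, and equals $H_1(M)=\Z/2$.
\end{proof}

\begin{proposition}\label{prop:pi1X}
$X$ contains a line and is simply connected.
\end{proposition}

\begin{proof}
Let $c\colon\Sigma\to X$ be a smooth map from a closed connected oriented surface. Consider the pairs $(u,s)$, where $s\in\Sigma$ and $u$ is a line in $X$ with a marked point $z_2$ mapped to $c(s)$. Let $\cA$ be the universal curve over this space, and call its free point $z_1$. Then $\cA$ is a closed manifold of dimension $2n-2$. We claim that, for a suitable orientation,
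\begin{equation}\label{eq:sweep}
\deg(\ev\colon\cA\to X)=\pm\langle c^*h,[\Sigma]\rangle .
\end{equation}

Let $\cB$ be the space of lines in $\CP^n$, together with $s\in\Sigma$ and distinct marked points, such that $u(z_1)\in X$ and $u(z_2)=c(s)$. The component of $\rd u(z_1)$ normal to $X$ is a section $\sigma$ of a complex line bundle over $\cB$. By (L2), its zero set is $\cA\setminus\{z_1=z_2\}$. By (L3), $\cB$ is an oriented manifold near this set, and $\sigma$ vanishes transversely. This orients $\cA$ away from a submanifold of codimension two, and hence everywhere.

Choose a regular value $x\notin c(\Sigma)$ of $\ev$. After perturbing $J$ away from $X$, the set $\cB_x=\{u(z_1)=x\}$ is a closed oriented surface. By (L1), it maps to $\Sigma$ with degree one. The left side of \eqref{eq:sweep} is, up to sign, the number of zeros of $\sigma$ on $\cB_x$. This is the degree of the bundle $T^*_{z_1}$ of cotangent lines at $z_1$.

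The universal curve over $\cB_x$ is a sphere bundle with disjoint sections $s_1$ and $s_2$. The class $\ev^*h-\mathrm{PD}[s_2]$ vanishes on the fibres and on $s_1$, so it is zero. Therefore
\[
\langle c^*h,[\Sigma]\rangle=s_2\cdot s_2=-s_1\cdot s_1=\deg T^*_{z_1},
\]
which proves \eqref{eq:sweep}.

Since $h|_X$ is not torsion, some $c$ makes \eqref{eq:sweep} non-zero. So $X$ contains a line. Now let $c$ be a sphere with $\langle c^*h,[S^2]\rangle=1$. Lift $c$ to the universal cover of $X$, and lift each line through the lifted marked point. This lifts $\ev\colon\cA\to X$, and Lemma \ref{lem:degree} gives $\pi_1(X)=1$.
\end{proof}

\subsection{Lines in the double}
We now choose $J$ on $\CP^{2n+1}$ preserving $TY$. The submanifolds $\Lambda_\pm\subset Y$ need not be $J$-holomorphic.

\begin{proposition}\label{prop:double}
The link $K_Y$ satisfies the hypothesis of Proposition \ref{prop:join}.
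\end{proposition}

\begin{proof}
Let $\cU$ be the universal curve over the space of lines with two marked points, mapped to $\Lambda_+$ and $\Lambda_-$. It is a sphere bundle over a closed manifold, with disjoint sections $s_+$ and $s_-$. By (L1), $\ev\colon\cU\to\CP^{2n+1}$ has degree one.

Let $\cU_Y\subset\cU$ be the union of the lines contained in $Y$. It is a closed submanifold of codimension two. Its normal space consists of the elements of the normal kernel that vanish at both marked points. By (L3), evaluation at any third point is an isomorphism on this space. This coorients, and so orients, $\cU_Y$.

If $z\in Y\setminus(\Lambda_+\cup\Lambda_-)$, a line of $\cU$ through $z$ meets $Y$ in three distinct points. By (L2) it lies in $Y$. Hence, if $z$ is a regular value of $\ev|_{\cU_Y}$, it is a regular value of $\ev$ with the same preimages and the same signs. We conclude that $\ev\colon\cU_Y\to Y$ has degree one.

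Pull back the circle bundle $K_Y\to Y$, and use hats for preimages in the circle bundles. We obtain a degree one map $\widehat\ev\colon\widehat\cU_Y\to K_Y$. By Lemma \ref{lem:degree}, every homology class of $K_Y\setminus\widehat\Lambda_-$ comes from
\[
\widehat\ev^{-1}(K_Y\setminus\widehat\Lambda_-)\subset\widehat\cU_Y\setminus\hat s_- .
\]
The space on the right deformation retracts onto its intersection with $\hat s_+$, which is mapped into $\widehat\Lambda_+$. So the image of $H_*(K_Y\setminus\widehat\Lambda_-)$ in $H_*(K_Y)$ is contained in the image of $H_*(\widehat\Lambda_+)$.

Each $\widehat\Lambda_\pm$ is a sphere of dimension $2n+1$ and codimension $2n$ in $K_Y$. The exact sequence
\[
H_j(K_Y\setminus\widehat\Lambda_-)\to H_j(K_Y)\to H_{j-2n}(\widehat\Lambda_-),
\]
with coefficients in $\F_p$, now proves the claim.
\end{proof}

\section{Homotopy type of the complement}\label{s4}

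Let $X\subset\CP^n$ be a symplectic hypersurface of degree two. We write $\overline M$ for the complement of an open tubular neighborhood of $X$.

\begin{proposition}\label{prop:RP}
$F$ is homotopy equivalent to $S^n$, and $M$ is homotopy equivalent to $\RP^n$. The map $\pi_1(\partial\overline M)\to\pi_1(\overline M)$ is an isomorphism.
\end{proposition}

\begin{proof}
$F$ is simply connected by Proposition \ref{prop:pi1M}. It is a homology sphere by Propositions \ref{prop:join} and \ref{prop:double}. So $F\simeq S^n$.

Since $F$ is $(n-1)$-connected, there is a map $S^n\to F$ intertwining the antipodal map with $T$. The Gysin sequence of $F\to M$ gives $H^*(M;\F_2)=\F_2[w]/(w^{n+1})$, where $w$ classifies the covering. Hence the quotient map $\RP^n\to M$ is an isomorphism on mod $2$ homology, and $S^n\to F$ has odd degree. As $T$ acts freely on the compact double cover of $\overline M$, its Lefschetz number vanishes. So $T$ acts on $H_n(F)$ by $(-1)^{n+1}$. Changing the equivariant map on the top cell by $\alpha\in\pi_n(F)=\Z$ therefore changes its degree by $2\alpha$. We can thus make the degree one, and then $\RP^n\to M$ is a homotopy equivalence.

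Finally, $\partial\overline M$ is a circle bundle over $X$ with Euler class $2h$. By Proposition \ref{prop:pi1X}, its fundamental group is $\Z/2$, generated by the meridian.
\end{proof}

\begin{proposition}\label{prop:core}
$\overline M$ is a closed tubular neighborhood of an embedded $\RP^n$.
\end{proposition}

\begin{proof}
For $n\ge3$, a $1$-connected map from a closed $n$-manifold to a $2n$-manifold is homotopic to an embedding \cite{Hae}. So we may take the homotopy equivalence $\RP^n\to M$ to be an embedding into the interior of $\overline M$. Let $W$ be the complement in $\overline M$ of an open tubular neighborhood of its image. Both boundary components of $W$ include by isomorphisms on $\pi_1=\Z/2$. By excision and duality with $\Z[\Z/2]$ coefficients, $W$ is an $h$-cobordism. The Whitehead group of $\Z/2$ is trivial and $\dim W\ge 6$, so $W$ is a product.
\end{proof}

We call such an embedding a \emph{core} of $M$.

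\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
The first two claims are Propositions \ref{prop:pi1X} and \ref{prop:core}. Since $H_j(\CP^n,X)\cong H^{2n-j}(M)=0$ for $j<n$, the last claim follows from the Hurewicz theorem.
\end{proof}

\section{From homotopy to isotopy}\label{s5}

In this section $n\ge 4$. We first move the complement of $X$ to that of the complex quadric, and then compare the two hypersurfaces by surgery. For general results on codimension two submanifolds with highly connected exterior, see \cite{KM,Fre}. We give a direct argument for our case.

\subsection{Isotopy of the cores}
Call an embedding $e\colon\RP^n\to\CP^n$ \emph{odd} if it is given with a lift $\tilde e\colon S^n\to S^{2n+1}$ satisfying $\tilde e(-u)=-\tilde e(u)$. With $\zeta=e^{\pi i/4}$, the spheres $\tilde e$ and $\zeta\tilde e$ are disjoint. We put
\[
\ell(e)=\lk(\tilde e,\zeta\tilde e).
\]

We use Dax's theorem \cite{Dax} in the following form. Let $e_t\colon N^n\to P^{2n}$ be a generic homotopy between embeddings of a closed manifold, with $n\ge4$. Its double points form a compact $1$-manifold, whose boundary consists of the points where $e_t$ is not an immersion. Let $E$ be the homotopy quotient, by the exchange of factors, of the homotopy fibre product $N\times^h_PN$. Let $\Delta=\mathbb P(TN)$, mapped to $E$ using constant paths. The double points define a class in the twisted normal bordism group $\Omega_1(E,\Delta)$. If this class vanishes, then $e_0$ and $e_1$ are isotopic. When $E$ is connected, the group is $H_1(E,\Delta;\Z^w)$, where $w$ is the orientation character of the double point manifold.

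\begin{proposition}\label{prop:dax}
For odd embeddings $e_0,e_1$ we have $\ell(e_0)\equiv\ell(e_1)\pmod 4$. If $\ell(e_0)=\ell(e_1)$, then $e_0$ and $e_1$ are isotopic.
\end{proposition}

\begin{proof}
Join the lifts by a homotopy $\tilde e_t$ of odd maps that induces a generic homotopy $e_t$. Let $\Gamma$ be the group of order $8$ acting on $Z=S^n\times S^n\times S^1$ and generated by
\[
(u,v,\lambda)\mapsto(-u,v,-\lambda),\qquad (u,v,\lambda)\mapsto(v,u,\bar\lambda).
\]
The double points are the solutions of
\begin{equation}\label{eq:double}
\tilde e_t(u)=\lambda\tilde e_t(v),\qquad u\ne\pm v,
\end{equation}
modulo $\Gamma$. Since $\CP^n\to BS^1$ is $(2n+1)$-connected, we may replace $E$ by the homotopy quotient of $Z$ by $\Gamma$.

The arc from $1$ to $i$ is a fundamental domain for the action of $\Gamma$ on $S^1$. Write $A$, $C$ and $B$ for the stabilizers of $1$, of an interior point, and of $i$. Then $A\cong(\Z/2)^2$ and $C\cong\Z/2$, while $B\cong\Z/4$ is generated by
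\[
b(u,v,\lambda)=(v,-u,-\bar\lambda).
\]
The map from $E$ to the double mapping cylinder of $K(A,1)\leftarrow K(C,1)\to K(B,1)$ is $n$-connected. The space $\Delta$ is the quotient of the unit tangent bundle of $S^n$ by $A$, and it maps to $K(A,1)$ by an isomorphism on $\pi_1$. Hence
\[
H_1(E,\Delta;\Z^w)\cong H_1(B,C;\Z^w).
\]

The solution set of \eqref{eq:double} is oriented as the preimage of the diagonal in $S^{2n+1}\times S^{2n+1}$. The element $b$ acts on the orientation of $S^n\times S^n$ by $(-1)^n(-1)^{n+1}=-1$, and it reverses $S^1$. On the target it exchanges the two factors, up to a simultaneous rotation, so it reverses the normal bundle of the diagonal. Thus $w(b)=-1$, and $w$ is trivial on $C=\langle b^2\rangle$. Since $H_1(B;\Z^w)=0$, there is an exact sequence
\[
0\to H_1(B,C;\Z^w)\to H_0(C;\Z)=\Z\to H_0(B;\Z^w)=\Z/2\to0 .
\]

So the Dax class is determined by an even integer $k$. This integer is the signed number of solutions of \eqref{eq:double} with $\lambda=\zeta$, counted modulo $C$. The group $C$ acts freely, and the signed number of all solutions with $\lambda=\zeta$ is the change in the linking number. Hence $\ell(e_1)-\ell(e_0)=\pm2k$, and both claims follow.
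\end{proof}

\begin{cor}\label{cor:neighborhood}
After a smooth ambient isotopy, a symplectic hypersurface $X$ of degree two and the complex quadric have a common closed tubular neighborhood.
\end{cor}

\begin{proof}
A core $e$ of $M$ lifts to a page of the open book $\arg f$, so it is odd. The sphere $\tilde e$ generates the homology of that page. The sphere $\zeta\tilde e$ generates the homology of another page, which is homotopy equivalent to the complement of the closure of the first. By Alexander duality, $\ell(e)=\pm1$. The same holds for the complex quadric. By Proposition \ref{prop:dax}, the two numbers agree and the two cores are isotopic. The claim follows from Proposition \ref{prop:core} and the uniqueness of tubular neighborhoods.
\end{proof}

\subsection{Surgery on the pair}
We use the following facts from \cite[\S13A]{Wal}, all in the oriented case. We have $L_{2n+1}(\Z)=0$. The group $L_{2n+1}(\Z[\Z/2])$ is zero for $n$ even and $\Z/2$ for $n$ odd. In the second case it is generated by the product of the Kervaire surgery problem with a circle representing the generator of $\Z/2$.

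\begin{proposition}\label{prop:surgery}
Let $X_0,X_1\subset\CP^n$ be simply connected submanifolds of codimension two and degree $d\in\{1,2\}$, with a common closed tubular neighborhood $\cN$. Let $\overline M$ be the closure of $\CP^n\setminus\cN$. Assume that $\pi_1(\partial\cN)\cong\pi_1(\overline M)\cong\Z/d$ via the inclusion. Then $X_0$ and $X_1$ are ambient isotopic.
\end{proposition}

\begin{proof}
Let $\pi_j\colon\cN\to X_j$ be the projections. The map $g=\pi_0|_{X_1}$ is a homotopy equivalence. Both normal bundles have Euler class $dh$, so $g$ is covered by a disc bundle map $\bar g\colon\cN\to\cN$. We have $\pi_0\bar g=g\pi_1\simeq\pi_0$ on $\cN$. Lift this homotopy over $\partial\cN$. It takes $\bar g|_{\partial\cN}$ to a map that differs from the identity by a map $\partial\cN\to S^1$, and the latter is null-homotopic because $H^1(\partial\cN;\Z)=0$. Hence $\bar g$ is homotopic to the identity as a map of $(\cN,\partial\cN)$. Using a collar, extend $\bar g$ to a map $\phi$ of $\CP^n$ which is homotopic to the identity and restricts to a homotopy equivalence of $(\overline M,\partial\overline M)$.

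View a homotopy from the identity to $\phi$ as a degree one normal map to $\CP^n\times I$, and make it transverse to $X_0\times I$. The preimage gives a normal map to $X_0\times I$ that is a homotopy equivalence on its boundary $X_0\sqcup X_1$. Its dimension $2n-1$ is odd and at least $7$. So there is a normal cobordism $U$, relative to the boundary, to a homotopy equivalence $V\to X_0\times I$. Attaching the pulled-back disc bundle over $U$ extends $U$ to a normal cobordism of the ambient map.

The exterior of $V$ is now the source of a normal map to $\overline M\times I$ that is a homotopy equivalence on the boundary. Its surgery obstruction lies in $L_{2n+1}(\Z[\Z/d])$, which is zero unless $d=2$ and $n$ is odd. In that case we may replace $U$ by its boundary connected sum with the Kervaire plumbing. This changes $V$ by a homotopy sphere. It changes the obstruction by the Kervaire problem times the meridian, that is, by the generator. So we may assume that the obstruction vanishes.

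Surgery on the exterior gives a pair $(W,V)$, whose ends are $(\CP^n,X_0)$ and $(\CP^n,X_1)$, such that both $V$ and its exterior are $h$-cobordisms. Apply the $s$-cobordism theorem first to $V$ and then to its exterior. We get a diffeomorphism
\begin{equation}\label{eq:product}
(\CP^n,X_0)\times I\cong(W,V)
\end{equation}
that is the identity on the lower end.

Moreover, $W$ is normally cobordant to $\CP^n\times I$ relative to the boundary. The obstruction of this cobordism lies in $L_{2n+2}(\Z)$. We remove it by a boundary connected sum with a plumbing, at a point away from $V$. This changes the exterior of $V$ by a homotopy sphere, so we still have a diffeomorphism \eqref{eq:product}. Surgery and the $h$-cobordism theorem now give $W\cong\CP^n\times I$ relative to both ends.

Composing with \eqref{eq:product}, we find a diffeomorphism of $\CP^n$ that takes $X_0$ to $X_1$ and is pseudo-isotopic to the identity. By Cerf's theorem for simply connected manifolds of dimension at least five \cite{Cer}, it is isotopic to the identity.
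\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Corollary \ref{cor:neighborhood} with Proposition \ref{prop:surgery}. The hypotheses on fundamental groups hold by Propositions \ref{prop:pi1M}, \ref{prop:pi1X} and \ref{prop:RP}.
\end{proof}

\begin{proposition}\label{prop:hyperplane}
For $n\ge4$, a symplectic hypersurface $X\subset\CP^n$ of degree one is unknotted.
\end{proposition}

\begin{proof}
Let $\cU_x$ be the universal curve over the space of lines through a point $x$. If $x\in M$, each of these lines meets $X$ once. So $\ev^{-1}(M)$ deformation retracts onto the section mapped to $x$, and $\ev\colon\ev^{-1}(M)\to M$ is null-homotopic. By Lemma \ref{lem:degree}, $M$ is contractible.

If $x\in X$, a line through $x$ and another point of $X$ lies in $X$. As in the proof of Proposition \ref{prop:double}, (L3) shows that the lines of $\cU_x$ contained in $X$ sweep out $X$ with degree one. They lift to the universal cover of $X$. So $X$ is simply connected and contains a line, and hence $\partial\overline M$ is simply connected.

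Thus $\overline M$ is a ball. After an isotopy it is also the exterior of a hyperplane, and Proposition \ref{prop:surgery} applies.
\end{proof}

\section{Knotted hypersurfaces of higher degree}\label{s6}

Fix $d\ge3$. Let $S=\{q_1=q_2=q_3=0\}\subset\CP^5$ be a smooth complete intersection of three quadrics. It is a K3 surface, and $h|_S$ is primitive of square $8$.

\subsection{A disconnected curve in a K3 surface}
The tori in the next proof follow Auroux's example \cite{Gir}.

\begin{proposition}\label{prop:K3}
There are disjoint non-empty closed symplectic surfaces $C_1,C_2\subset S$ and integral classes $a_1,a_2$ with $[C_j]=d\,a_j$ and $a_1+a_2=\mathrm{PD}(h)$.
\end{proposition}

\begin{proof}
Write $\rd x_{jk}=\rd x_j\wedge\rd x_k$, and give $T^4=\R^4/\Z^4$ the symplectic form
\[
\omega_T=2(\rd x_{12}+\rd x_{34}+\rd x_{13}+\rd x_{42}).
\]
It is the real part of a constant holomorphic $2$-form $\Omega$ for some linear complex structure. Let $S'$ be the Kummer surface, that is, the minimal resolution of $T^4/\pm1$. The form $\Omega$ induces a holomorphic symplectic form on $S'$. By Yau's theorem \cite{Yau} and hyperk\"ahler rotation, its real part $\omega'$ is K\"ahler for another K3 complex structure on $S'$.

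Choose disjoint sets $A,B\subset\R/\Z$ of $2d$ points each, invariant under $-1$ and avoiding $0$ and $1/2$. Consider the two families of tori
\begin{align*}
&\{x_1=x_2=a\},\quad\{x_3=x_4=a\}\qquad(a\in A),\\
&\{x_1=x_3=b\},\quad\{x_4=x_2=b\}\qquad(b\in B).
\end{align*}
All these tori are symplectic. Within each family they meet transversely and positively. The two families are disjoint, since a common point would have a coordinate in $A\cap B$. Both families are invariant under $-1$ and avoid its fixed points, so they descend to $S'$. Smoothing the double points gives disjoint symplectic surfaces $C_1$ and $C_2$.

Before smoothing, each $C_j$ consists of $d$ homologous tori of one type and $d$ of another. So $[C_j]=d\,a_j$ for an integral class $a_j$. The classes $\mathrm{PD}(a_1+a_2)$ and $[\omega']$ vanish on the exceptional spheres and have the same pull-back to $T^4$, so they agree. In particular $[\omega']$ is integral, and its square is $\frac12\int\omega_T^2=8$.

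This class is primitive. Indeed, the image of the torus $\{x_3=x_4=0\}$ in $T^4/\pm1$ has area $1$. It can be closed up to a cycle in $S'$ of the same area, because the exceptional spheres have simply connected neighborhoods on which $\omega'$ is exact.

The moduli space of K3 surfaces with a primitive polarization of degree $8$ is connected \cite[Chapter 6]{Huy}. By Moser's argument, $(S',\omega')$ is therefore symplectomorphic to $S$, with the Fubini--Study form scaled to represent $h$.
\end{proof}

Put $C=C_1\cup C_2$, and let $K_S$ be the link of $S$. It is a simply connected $5$-manifold, since $h|_S$ is primitive. Choose a section $g_S$ of $\cO(d)|_S$ that cuts out $C$ transversely and positively, and view it as a function on $K_S$. Then $|\partial g_S|>|\bar\partial g_S|$ along $C$.

\begin{proposition}\label{prop:page}
Let $p$ be a prime dividing $d$. There are a $1$-cycle $\gamma$ in $\{\re g_S<0\}$ and a $4$-chain $A$ in $K_S$ with boundary in $\{\re g_S>0\}$, both with coefficients in $\F_p$, such that $A\cdot\gamma=1$.
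\end{proposition}

\begin{proof}
The group $H_1(S\setminus C)$ is generated by meridians, with relations given by intersecting $2$-cycles with $C$. Both classes $[C_j]$ are divisible by $d$. So there is a surjection $\pi_1(S\setminus C)\to(\Z/d)^2$ that sends the meridians of $C_j$ to the $j$-th basis vector.

The set $F_S=\{g_S\in\R_{>0}\}\subset K_S$ is the cyclic cover of $S\setminus C$ defined by the sum of the two coordinates. Hence $\pi_1(F_S)$ surjects onto the kernel of the sum, which is $\Z/d$, and $H_1(F_S;\F_p)\ne0$. The set $\{\re g_S\le0\}$ is a compact manifold with boundary, and its interior is $F_S\times\R$. Take a non-zero class $\gamma$ in its first homology. The chain $A$ exists by Poincar\'e--Lefschetz duality.
\end{proof}

\subsection{Smoothing a singular hypersurface}
Let $n\ge8$, and use coordinates $y\in\C^6$ and $x\in\C^{n-5}$ on $\C^{n+1}$. Then $S\subset\CP^n$ is cut out transversely by
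\[
u=(q_1(y),q_2(y),q_3(y),x)\in\C^{n-2}.
\]
Define a polynomial on $\C^{n-2}$ by
\[
\Phi(q,x)=\sum_jx_j^d+
\begin{cases}
\sum_{i=1}^3q_i^{d/2}& d\text{ even},\\[2pt]
\sum_{i=1}^3x_iq_i^{(d-1)/2}& d\text{ odd}.
\end{cases}
\]
It is weighted homogeneous of degree $d$, with weight $2$ on $q$ and weight $1$ on $x$. Since $d\ge3$, the origin is a critical point of $\Phi$, and it is the only one. So $f_0=\Phi(u)$ is a polynomial of degree $d$ on $\C^{n+1}$. Near $S$, the singular locus of its zero set is exactly $S$.

Let $r$ be the nearest point retraction onto $K_S$ in $S^{2n+1}$. It commutes with the circle action. The map $(r,u)$ identifies a neighborhood of $K_S$ with $K_S\times D$, for a small ball $D\subset\C^{n-2}$. Choose a neighborhood $U$ of $S$ whose closure contains no other singular point of $\{f_0=0\}$. Choose a smooth section $g$ of $\cO(d)$ with the following properties:
\begin{enumerate}
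\item $g=g_S\circ r$ near $K_S$;
\item outside $U$, $g$ is a polynomial $g_0$ that defines a smooth complex hypersurface.
\end{enumerate}
Put $f=f_0+\epsilon g$. After shrinking $D$, we have
\begin{equation}\label{eq:split}
f(\kappa,u)=\Phi(u)+\epsilon g_S(\kappa)\qquad\text{on }K_S\times D.
\end{equation}

\begin{proposition}\label{prop:smoothing}
For small $\epsilon>0$, the section $f$ is a defining function of a symplectic hypersurface.
\end{proposition}

\begin{proof}
The pencil $f_0+\epsilon g_0$ has only finitely many singular members, so there is nothing to check outside $U$. Suppose that there are $\epsilon_k\to0$ and zeros $z_k\in\overline U$ of the corresponding sections at which $|\partial f|\le|\bar\partial f|$. We may assume $z_k\to z$, and we work in a holomorphic trivialization near $z$.

Since $\bar\partial f=\epsilon_k\bar\partial g$, both $f_0$ and $\rd f_0$ are $O(\epsilon_k)$ at $z_k$. Hence $z\in S$. Near $z$, the functions $u$ are part of a holomorphic coordinate system, and $f_0=\Phi(u)$. Euler's identity gives $|\Phi|\le\mathrm{const}\cdot|u|\,|\rd\Phi|=o(\epsilon_k)$ at $z_k$. As $f(z_k)=0$, it follows that $g(z)=0$, that is, $z\in C$.

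Restrict $\partial f$ to the level set of $u$ through $z_k$, on which $f_0$ is constant. This gives
\[
\liminf_k\epsilon_k^{-1}|\partial f(z_k)|\ge|\partial g_S(z)|.
\]
By property (1), $\rd g(z)$ vanishes on the orthogonal complement of $T_zS$. Therefore $\epsilon_k^{-1}|\bar\partial f(z_k)|\to|\bar\partial g_S(z)|$. This contradicts $|\partial g_S(z)|>|\bar\partial g_S(z)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knotted}]
The Milnor fibre of $\Phi$ has non-zero homology in degree $n-3$ \cite{Mil}. Its Seifert form is unimodular by Alexander duality. So, for small $\delta>0$, there are $(n-3)$-cycles in $\{\Phi=\pm\delta\}\cap D$ whose weighted cones $D_\pm\subset D$ satisfy $D_+\cdot D_-=1$. The chains $D_\pm$ have dimension $n-2$. On $D_\pm$ we have $\pm\Phi\in[0,\delta]$, and on $\partial D_\pm$ we have $\Phi=\pm\delta$.

Take $\epsilon$ as in Proposition \ref{prop:smoothing}, with $\epsilon\max|g_S|<\delta$, and let $X=\{f=0\}$. Let $A$ and $\gamma$ be as in Proposition \ref{prop:page}. Since $K_S$ is simply connected, $\gamma=\partial G$ for a $2$-chain $G$ in $K_S$. Consider the following cycles in $K_S\times D\subset S^{2n+1}$, with coefficients in $\F_p$:
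\[
Z_+=\partial(A\times D_+),\qquad Z_-=\partial(G\times D_-)=\gamma\times D_-\pm G\times\partial D_- .
\]
They have dimensions $n+1$ and $n-1$. By \eqref{eq:split}, $\re f>0$ on $Z_+$ and $\re f<0$ on $Z_-$. Since $D_+$ is disjoint from $\partial D_-$,
\[
\lk(Z_+,Z_-)=\pm(A\times D_+)\cdot(\gamma\times D_-)=\pm(A\cdot\gamma)(D_+\cdot D_-)=\pm1 .
\]
Hence $Z_+$ is not a boundary in $\{\re f>0\}\cap S^{2n+1}\cong F\times\R$, and $H_{n+1}(F;\F_p)\ne0$.

A Weinstein manifold of dimension $2n$, such as the complement of a smooth complex hypersurface in $\CP^n$, has the homotopy type of an $n$-dimensional complex. So do its covering spaces. The remaining claims follow.
\end{proof}

\begin{remark}
If $d$ is a power of $p$, then $\F_p[\Z/d]$ is an iterated extension of trivial modules. So $H_{n+1}(F;\F_p)\neq0$ implies $H^{n-1}(\CP^n,X;\F_p)\cong H_{n+1}(M;\F_p)\ne0$. In particular, the Lefschetz hyperplane theorem fails for symplectic cubics in $\CP^8$.
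\end{remark}

Corollary \ref{cor:degree} follows from Theorem \ref{thm:main}, Theorem \ref{thm:knotted} and Proposition \ref{prop:hyperplane}.

\begin{thebibliography}{McD91}

\bibitem[Aur97]{Aur} D.~Auroux, \emph{Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.

\bibitem[Cer70]{Cer} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[CM07]{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007), 281--356.

\bibitem[Dax72]{Dax} J.-P.~Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. (4) 5 (1972), 303--377.

\bibitem[Don96]{Don} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

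\bibitem[Fre76]{Fre} M.~H.~Freedman, \emph{Uniqueness theorems for taut submanifolds}, Pacific J. Math. 62 (1976), 379--387.

\bibitem[Gir17]{Gir} E.~Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. 13 (2017), 369--388.

\bibitem[Gro85]{Gro85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hae61]{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. 36 (1961), 47--82.

\bibitem[Huy16]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[KM72]{KM} M.~Kato and Y.~Matsumoto, \emph{Simply connected surgery of submanifolds in codimension two, I}, J. Math. Soc. Japan 24 (1972), 586--608.

\bibitem[KO24]{KO} M.~Kwon and T.~Oba, \emph{Symplectic fillings of unit cotangent bundles of spheres and applications}, arXiv:2402.10363.

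\bibitem[McD91]{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991), 651--671.

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem[Mil68]{Mil} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Princeton University Press, 1968.

\bibitem[Oka73]{Oka} M.~Oka, \emph{On the homotopy types of hypersurfaces defined by weighted homogeneous polynomials}, Topology 12 (1973), 19--32.

\bibitem[Pie22]{Pie} A.~Pieloch, \emph{Fundamental groups of rationally connected symplectic manifolds}, arXiv:2212.07882.

\bibitem[ST71]{SebT} M.~Sebastiani and R.~Thom, \emph{Un r\'esultat sur la monodromie}, Invent. Math. 13 (1971), 90--96.

\bibitem[She00]{She} V.~Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.

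\bibitem[ST05]{ST} B.~Siebert and G.~Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005), 959--1020.

\bibitem[Sik01]{Sik} J.-C.~Sikorav, \emph{The gluing construction for normally generic $J$-holomorphic curves}, arXiv:math/0102004.

\bibitem[Wal99]{Wal} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., American Mathematical Society, 1999.

\bibitem[Yau78]{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\bibitem[Zho25]{Zho25} Z.~Zhou, \emph{Unknottedness of symplectic submanifold fillings}, arXiv:2506.06807.

\bibitem[Zho26]{Zho26} Z.~Zhou, \emph{Symplectic $\CP^n$ recognition and filling rigidity via Rabinowitz Floer homology}, arXiv:2611.23833.

\end{thebibliography}

\end{document}
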